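\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\e}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\lec}{\lesssim}
\newcommand{\gec}{\gtrsim}
\newcommand{\rb}{\bar r}
\newcommand{\zb}{\bar z}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Ef}{E_{\mathrm{far}}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\arsinh}{arsinh}

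\title{Dissipation rates and annihilation for anti-parallel vortex rings in a slightly viscous fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the head-on collision of vortex rings for the unforced three-dimensional Navier--Stokes equations with small viscosity $\nu$. For every axisymmetric, swirl-free, anti-parallel flow we prove a sharp decay law for the kinetic energy. It shows that the energy is dissipated in time $O(\nu^{-1/2})$, far shorter than the diffusive time $\nu^{-1}$. We then follow two thin rings, or two circular vortex filaments, through their collision. They obey Dyson's law almost until their cores touch, and then lose their energy abruptly. In particular, the flow issuing from two fixed anti-parallel filaments tends to rest as $\nu\to0$, strongly in $L^2(\R^3)$, at every positive time.
\end{abstract}

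\tableofcontents

\section{Introduction}

The velocity $u$ and pressure $p$ of an incompressible fluid of viscosity $\nu>0$ filling $\R^3$ obey the Navier--Stokes equations
\begin{equation}\label{NS}
\p_t u+(u\cdot\nabla)u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u^0 .
\end{equation}
Vortex stretching is believed to be the means by which such a fluid loses its energy quickly even when $\nu$ is small. We prove this for the classical example of stretching, the collision of two vortex rings.

\subsection{Axisymmetric, swirl-free flows}

In cylindrical coordinates, let $u=u_r(r,z,t)e_r+u_z(r,z,t)e_z$. The scalar vorticity $\om=\p_ru_z-\p_zu_r$ and the relative vorticity $\xi=\om/r$ satisfy
\begin{align}
\p_t\om+\p_r(u_r\om)+\p_z(u_z\om)&=\nu\Big(\p_z^2\om+\p_r\big(\tfrac1r\p_r(r\om)\big)\Big),\label{omeq}\\
\p_t\xi+u\cdot\nabla\xi&=\nu\big(\Delta+\tfrac2r\p_r\big)\xi ,\label{xieq}
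\end{align}
where $\Delta$ is the Laplacian of $\R^3$. We take $u^0\in L^2$ with $\curl u^0$ in the Schwartz class. The solution is then global and smooth \cite{Lady,UY}. Its vorticity stays in the Schwartz class, and its velocity decays at least like the inverse cube of the distance.

\subsection{Anti-parallel vortex rings}

We call the flow \emph{anti-parallel} if
\begin{equation}\label{ass}
\om^0(r,-z)=-\om^0(r,z),\qquad \om^0\ge0\ \text{ on }\ \Pi_+=\{r>0,\ z>0\},\qquad \om^0\not\equiv0 .
\end{equation}
These conditions persist, by uniqueness and the maximum principle for \eqref{xieq}. Moreover $\|\xi\|_\infty$ and the circulation $\int_{\Pi_+}\om\,drdz$ do not increase. The energy and the enstrophy,
\[
E=\int_{\Pi_+}r|u|^2\,drdz=\frac1{4\pi}\|u\|_{L^2(\R^3)}^2,\qquad \cE=\int_{\Pi_+}r\om^2\,drdz ,
\]
are related by
\begin{equation}\label{energy}
\dot E=-2\nu\cE .
\end{equation}

This configuration goes back to Helmholtz \cite{Helm} and Dyson \cite{Dyson}, who predicted that the rings approach one another and expand. It has been much studied in the laboratory and by computation, see e.g.\ \cite{LN,Chu}.

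For $\nu=0$ the expansion is now fairly well understood. For all anti-parallel data, the radial moment $R(t)=\int_{\Pi_+}r^2\om\,drdz$ was shown to grow at least like $t^{2/15-\e}$ by Choi and Jeong \cite{CJ}, like $t^{3/4-\e}$ by Gustafson, Miller and Tsai \cite{GMT}, like $t/\log t$ by Egamberganov and Yao \cite{EY}, and like $t^{3/2-\e}$ by Cao, Fan and Qin \cite{CFQ}. It grows at most like $t^2$ \cite{EY}. Del Pino, Juneman, Musso and Wei \cite{DJMW} have constructed a solution with this rate, confirming the scenario of \cite{CGV}.

These results do not say what a collision does to a viscous fluid. The energy identity \eqref{energy} only becomes significant after the solution has separated from its inviscid limit. That regime is our subject.

\subsection{Results}

Our estimates are expressed through the mixed moment of \cite{CFQ},
\[
M(t)=\int_{\Pi_+}\Phi\,\om\,drdz,\qquad \Phi(r,z)=\int_0^z\sqrt{r^2+s^2}\,ds .
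\]
The first result is a decay law for all anti-parallel flows.

\begin{theorem}\label{decay}
There is an absolute constant $C$ such that every solution of \eqref{NS} as above satisfying \eqref{ass} obeys
\begin{equation}\label{law}
E(t)\le C\,\frac{M(0)^{3/2}}{\nu^{1/2}\,t}\qquad\text{for all } t>0 .
\end{equation}
For fixed $u^0$ and $0<\nu\le1$, let $T_\nu$ be the time at which half of the energy has been dissipated. Then, with constants $c_1,c_2>0$ depending only on $u^0$,
\begin{equation}\label{half}
c_1\nu^{-1/3}\le T_\nu\le c_2\nu^{-1/2},\qquad \sup_{t\ge0}\cE(t)\ge c_1\nu^{-1/2}.
\end{equation}
\end{theorem}

The right side of \eqref{law} involves neither the initial energy nor the size of the vorticity, and it is small if the vorticity lies close to the plane $z=0$. Our main result shows that thin rings, started far apart, bring themselves into this position.

Fix $h_0>0$ and a smooth non-increasing function $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We take rings of unit radius and circulation with Gaussian cores of size $a$. For $x=(r,z)\in\Pi_+$, set
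\begin{equation}\label{data}
\om^0(x)=g_a(x-x_0)\,\chi\Big(\frac{4|x-x_0|}{\min(1,h_0)}\Big),\qquad g_a(x)=\frac{e^{-|x|^2/4a^2}}{4\pi a^2},\qquad x_0=(1,h_0),
\end{equation}
and extend oddly in $z$. Let
\[
\delta=\max(a,\sqrt\nu),\qquad L_*=\log\frac1\delta,\qquad T=\frac{4\pi h_0}{L_*} .
\]
Thus $T$ is the time in which a ring moving at Kelvin's speed reaches the plane $z=0$. No relation between $a$ and $\nu$ is assumed.

\begin{theorem}\label{main}
Fix $0<\theta<1$, and let $u$ be the solution with data \eqref{data}. For $\delta$ small there are a time $t_*=(1+o(1))T$ and a curve $X(t)=(\sr(t),h(t))$, $0\le t\le t_*$, with $h$ decreasing to $h(t_*)=\delta^{1-\theta}$, such that:
\begin{enumerate}
\item (Approach.) For $0\le t\le t_*$,
\[
\int_{|x-X|<h/\sqrt{L_*}}\om\,drdz=1-o(1),\qquad h(t)=h_0\Big(1-\frac tT\Big)+o(1).
\]
\item (Expansion.) For $T/2\le t\le t_*$,
\[
E(t)=(1+o(1))\frac{L_*}{2\pi},\qquad \sr(t)\log\frac{h(t)}\delta=(1+o(1))L_* .
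\]
\item (Annihilation.) For all $t>t_*$,
\[
E(t)\le C(h_0,\theta)\,\frac{\delta^{\frac32(1-\theta)}}{\nu^{1/2}\,(t-t_*)} .
\]
\end{enumerate}
Here $o(1)\to0$ as $\delta\to0$, uniformly in $t$, $a$ and $\nu$.
\end{theorem}

Suppose $a\le\nu^{1/3+\e}$, and choose $\theta$ small. Then the energy is of order $\log(1/\nu)$ at time $t_*$, and falls to a positive power of $\nu$ within a time which is also a positive power of $\nu$.

Since the theorem is uniform as $a\to0$, it applies to an initial datum independent of the viscosity. By a \emph{filament solution} we mean any limit of the solutions with data \eqref{data}, as $a\to0$ with $\nu$ fixed. We will see that, for small $\nu$, such limits exist and solve \eqref{NS}. Their initial vorticity consists of two circular filaments, of circulations $\pm1$, at heights $\pm h_0$.

\begin{corollary}\label{fil}
Let $\e>0$. For $\nu$ small enough, every filament solution satisfies
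\[
\|u(t)\|_{L^2(\R^3)}^2\le\frac{\nu^{\frac14-\e}}t\qquad\text{for all }\ t\ge(1+\e)\frac{8\pi h_0}{\log(1/\nu)} .
\]
In particular $u(t)\to0$ in $L^2(\R^3)$ as $\nu\to0$, for every $t>0$.
\end{corollary}

\begin{remark}
A single filament behaves in the opposite way. Gallay and \v Sver\'ak \cite{GS24} proved that it remains a thin Gaussian ring for a time which is a positive power of $1/\nu$, so its energy at a fixed time tends to infinity. Earlier results on thin viscous rings \cite{BM,BCM22} concern one ring, or rings which stay apart. To our knowledge, Theorem~\ref{main} is the first description of Navier--Stokes vortex rings through and beyond a collision at high Reynolds number.
\end{remark}

\begin{remark}
The inequality \eqref{law} is attained, up to the constant, for every large value of the dimensionless ratio $M(0)/(\nu^2t)$; see Section~\ref{proof1}. We also show there that rings with $a\ge\nu^{1/4-\e}$ lose only $o(1)$ of their energy on bounded time intervals, so some thinness is necessary for annihilation. We do not close the gap between the exponents $1/4$ and $1/3$ for $a$, nor the corresponding gap in \eqref{half}. Annihilation here refers to the velocity in $L^2$: we do not prove that the circulation in $\Pi_+$ disappears. Note also that filaments have infinite energy, so Corollary~\ref{fil} is not a statement about anomalous dissipation for a fixed datum in $L^2$.
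\end{remark}

\begin{remark}
The strategy of bounding the kinetic energy by monotone moments comes from \cite{CJ,GMT}. The monotonicity of $M$ for $\nu=0$, and its use with a second multiplier to bound the local energy, are due to \cite{CFQ}. For Theorem~\ref{decay} we add the observation that $\Phi$ is annihilated by the adjoint viscous operator, a second multiplier compatible with viscosity, and an inequality of Nash type.

Most of the work goes into Theorem~\ref{main}. The usual energy method for thin rings \cite{BCM00} confines all but a logarithmically small fraction of the vorticity. This is far from enough, since we need $M\ll\nu^{1/3}$, and vorticity left at height one contributes its full mass to $M$. We therefore compare the energy with that of an ideal Gaussian ring up to a power of $\delta$. Energy comparisons of high precision also underlie \cite{GS24} and, in the plane, \cite{Meyer}. Ours uses parabolic symmetrization in the spirit of \cite{Bandle}, and needs no approximate solution.
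\end{remark}

\subsection{Organization}

Section~\ref{sec2} contains the proof of Theorem~\ref{decay}. Theorem~\ref{main} rests on a continuity argument, set up in Section~\ref{setup}. The motion of the core is derived in Section~\ref{motion}, its concentration in Sections~\ref{gauss} and~\ref{conc}, and its loss of energy in Section~\ref{loss}. Section~\ref{proof2} assembles these estimates.

\subsection{Notation}

Points of $\Pi_+$ are written $x=(r,z)$ and $y=(\rb,\zb)$, and we set $\rho=|x|$ and $y^*=(\rb,-\zb)$. The set $B(x,s)$ is a disc in the $(r,z)$ plane. Unless otherwise indicated, spatial integrals are over $\Pi_+$ with respect to $dr\,dz$, and $\iint k\,f_1f_2$ stands for $\iint k(x,y)f_1(x)f_2(y)\,dxdy$. We write $A\lec B$ for $A\le CB$, and $A\sim B$ for $A\lec B\lec A$.

\section{Moments and the decay of the energy}\label{sec2}

\subsection{Biot--Savart law}

We have $u=\frac1r(\p_z\psi,-\p_r\psi)$ and $E=\iint G\,\om\om$, where $\psi(x)=\int G(x,y)\om(y)\,dy$ and
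\begin{equation}\label{G}
G(x,y)=G_0(x,y)-G_0(x,y^*),\qquad G_0(x,y)=\frac{\sqrt{r\rb}}{2\pi}F(S),\qquad S=\frac{|x-y|^2}{r\rb}.
\end{equation}
The function $F(s)=\int_0^\pi[2(1-\cos\vartheta)+s]^{-1/2}\cos\vartheta\,d\vartheta$ satisfies $F>0$, $F'<0$, and
\begin{equation}\label{F}
F(s)=\tfrac12\log\tfrac1s+\log8-2+O(s\log\tfrac1s)\quad(s\to0),\qquad F(s)=O(s^{-3/2})\quad(s\to\infty).
\end{equation}
These expansions may be differentiated \cite{FS}. They imply that the kernel in $u(x)=\int K(x,y)\om(y)\,dy$ obeys (see also \cite{GS15})
\begin{equation}\label{K}
|K(x,y)|\lec|x-y|^{-1}.
\end{equation}
The function $f=G(\cdot,y)/\sqrt{r\rb}\ge0$ solves $-(\p_r^2+\p_z^2)f+\frac3{4r^2}f=\delta_y$, and vanishes on $\p\Pi_+$ and at infinity. By the maximum principle it lies below the Green function of the half-plane $z>0$:
\begin{equation}\label{Gbound}
0\le G(x,y)\le\frac{\sqrt{r\rb}}{2\pi}\log\frac{|x-y^*|}{|x-y|} .
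\end{equation}
Letting $z=\zb\to0$ here shows that $0<-2sF'(s)\le1$.

\subsection{Monotonicity of the mixed moment}

Incompressibility gives
\begin{align*}
\om u_r&=\p_r(u_ru_z)+\tfrac1r u_ru_z+\tfrac12\p_z(u_z^2-u_r^2),\\
\om u_z&=\tfrac12\p_r(u_z^2-u_r^2)-\p_z(u_ru_z)-\tfrac1r u_r^2 .
\end{align*}
Let $\phi$ be a weight vanishing on $z=0$, and let $\cL=\p_r^2+\p_z^2-\frac1r\p_r$. From \eqref{omeq} and integration by parts,
\begin{align}
\frac d{dt}\int\phi\,\om&=\int\om\,u\cdot\nabla\phi+\nu\int\om\,\cL\phi-2\nu\int_0^\infty(\phi\,\xi)(0,z)\,dz,\label{weak}\\
\int\om\,u\cdot\nabla\phi&=\int Q_\phi-\frac12\int_0^\infty(u_z^2\,\p_z\phi)(0,z)\,dz,\label{form}
\end{align}
where
\[
Q_\phi=\big(\p_z^2\phi-\p_r^2\phi+\tfrac1r\p_r\phi\big)u_ru_z+\p_r\p_z\phi\,(u_r^2-u_z^2)-\tfrac1r\p_z\phi\,u_r^2 .
\]
The weights used below grow at most quadratically, and their second derivatives have at worst a logarithmic singularity on the axis, where $u_r,\om=O(r)$. So the integrations by parts are justified.

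Put $c=r/\rho$, $s=z/\rho$, $u_\rho=cu_r+su_z$ and $u_\tau=cu_z-su_r$. Since $\p_z\Phi=\rho$ and $\p_r\Phi=r\arsinh(z/r)$, we have $\p_z^2\Phi=s$, $\p_r\p_z\Phi=c$ and $\p_r^2\Phi-\frac1r\p_r\Phi=-s$. Therefore
\begin{equation}\label{QPhi}
\cL\Phi=0,\qquad Q_\Phi=-u_\tau^2/c ,
\end{equation}
and $M$ is non-increasing for every $\nu$:
\begin{equation}\label{Mdot}
-\dot M=\int\frac{u_\tau^2}c+\int_0^\infty\Big(\frac z2u_z^2+\nu z^2\xi\Big)(0,z)\,dz .
\end{equation}
We also note that $z\rho/2\le\Phi\le z\rho$. A second weight shows that the energy leaves bounded regions.

\begin{lemma}\label{local}
For all $\ell>0$ and $0\le t_1<t_2$,
\[
\int_{t_1}^{t_2}\!\!\int_{\rho\le\ell}r|u|^2\le\frac14\int_{t_1}^{t_2}E\,dt+C\ell M(0).
\]
\end{lemma}

\begin{proof}
Take $\phi=zg(\rho)$ with $g=\rho^2/(\rho+\ell)$. Then $0\le\phi\le2\Phi$ and $\cL\phi=s(\rho g''+2g')\ge0$, while $0\le\p_z\phi\le3z$ on the axis. A computation gives
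\[
Q_\phi=\Big(g'-\frac g\rho\Big)\frac{u_r^2}c-g'\,\frac{u_\tau(u_\tau-su_r)}c-(\rho g''-g')\,s\,u_\rho u_\tau .
\]
Here $g'-g/\rho=\rho\ell/(\rho+\ell)^2$, and $g/\rho$, $g'$, $\rho g''$ are all $O(\rho/(\rho+\ell))$. Substituting $u_r=cu_\rho-su_\tau$ and using Young's inequality,
\[
Q_\phi\ge\frac{\ell\,r|u|^2}{(\rho+\ell)^2}-\frac{C\rho}{\rho+\ell}\Big(|u_\rho u_\tau|+\frac{u_\tau^2}c\Big)
\ge\frac{r|u|^2}{4\ell}\Big(\mathbf 1_{\rho\le\ell}-\frac14\Big)-C\frac{u_\tau^2}c .
\]
The last term and the axis terms in \eqref{weak}--\eqref{form} are controlled by \eqref{Mdot}. Thus
\[
\frac d{dt}\int\phi\,\om\ge\frac1{4\ell}\Big(\int_{\rho\le\ell}r|u|^2-\frac E4\Big)+C\dot M .
\]
Integrate in time, using $0\le\int\phi\,\om\le2M(0)$.
\end{proof}

\subsection{An upper bound for the kinetic energy}

Energy far from the origin forces the enstrophy to be large.

\begin{lemma}\label{nash}
For all $\ell>0$,
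\[
E\le2\int_{\rho\le\ell}r|u|^2+CM\,\ell^{-1/2}\cE^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\zeta=0$ for $\rho\le e^{-4}\ell$ and $\zeta=1$ for $\rho\ge\ell$, with $\zeta$ linear in $\log\rho$ in between. Then $|\nabla\zeta|\le1/(4r)$. By Hardy's inequality $\int\psi^2r^{-3}\le\int(\p_r\psi)^2r^{-1}\le E$, so
\[
\int\zeta\,r|u|^2=\int\zeta\psi\om-\int\frac\psi r\nabla\zeta\cdot\nabla\psi\le\int\zeta\psi\om+\frac E4\le\iint G\,(\zeta\om)(\zeta\om)+\frac E2 .
\]
The last step is the Cauchy--Schwarz inequality for the energy.

Let $f=\sqrt r\,\zeta\om$, extended by zero to $r<0$ and oddly in $z$. Its Fourier transform in $\R^2$ satisfies $|\hat f(k)|\lec|k|\int zf$. By \eqref{Gbound}, for any $N>0$,
\[
\iint G\,(\zeta\om)(\zeta\om)\lec\int_{\R^2}\frac{|\hat f(k)|^2}{|k|^2}\,dk\lec N^2\Big(\int zf\Big)^2+N^{-2}\int f^2 .
\]
Now $\int f^2\le\cE$ and $\int zf\lec M\ell^{-1/2}$. Optimizing in $N$ completes the proof.
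\end{proof}

\subsection{The decay law and the proof of Theorem~\ref{decay}}\label{proof1}

Combine Lemmas~\ref{local} and~\ref{nash} on $[t,2t]$, and choose $\ell=(\int_t^{2t}\cE^{1/2})^{2/3}$. With \eqref{energy} this gives
\[
tE(2t)\le\int_t^{2t}E\lec M(0)\Big(\int_t^{2t}\cE^{1/2}\Big)^{2/3}\le M(0)\Big(\frac{tE(t)}{\nu}\Big)^{1/3}.
\]
Hence the finite quantity $y=\sup_{t\le t_1}tE(t)$ satisfies $y\lec M(0)\nu^{-1/3}y^{1/3}$ for every $t_1$. This is \eqref{law}. The upper bound on $T_\nu$ follows, and so does $\sup\cE\ge E(0)/(4\nu T_\nu)\ge c_1\nu^{-1/2}$.

For the lower bound on $T_\nu$ we use the argument of \cite{EY}. The viscous contribution to $\dot R$ is $-\nu\int_0^\infty r^2\p_z\om(r,0)\,dr\le0$. So $\dot R\le2\int ru_r\om\le2(E\cE)^{1/2}$, and also $\cE\le\|\xi^0\|_\infty R$. Integrating and using \eqref{energy},
\begin{equation}\label{slow}
E(0)-E(t)\le2\nu t\,\|\xi^0\|_\infty\Big(R(0)^{1/2}+t\,\|\xi^0\|_\infty^{1/2}E(0)^{1/2}\Big)^2 .
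\end{equation}
This gives $T_\nu\ge c_1\nu^{-1/3}$. \qed

\medskip
To see that \eqref{law} is sharp, take $\om^0=f(r-n,z)$ with a fixed $0\le f\in C_c^\infty(\Pi_+)$ and $n$ large. Then $E(0)\sim M(0)\sim n$, $R(0)\sim n^2$ and $\|\xi^0\|_\infty\sim1/n$. For $t=n$, and $\nu$ a small multiple of $1/n$, \eqref{slow} gives $E(t)\ge E(0)/2$. Both sides of \eqref{law} are then of order $n$, while $M(0)/(\nu^2t)\sim n^2$.

For the data \eqref{data} and bounded $t$, the right side of \eqref{slow} is $O(\nu a^{-4}\log\frac1a)$. This tends to zero with $\nu$ if $a\ge\nu^{1/4-\e}$.

\section{The collision of thin rings}\label{sec3}

By Theorem~\ref{decay}, our main task is to show that $M$ falls to $O(\delta^{1-\theta})$. In this section constants may depend on $h_0$ and $\theta$, and $o(\cdot)$ refers to $\delta\to0$.

\subsection{Position, core size and energy deficit}\label{setup}

The energy of an ideal pair of Gaussian rings, at $(r,\pm z)$ and with core size $\si/\sqrt r$, is
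\begin{equation}\label{H}
H(r,z)=\frac r{2\pi}\Big[\log\frac{8r^{3/2}}\si+c_*-2-F\Big(\frac{4z^2}{r^2}\Big)\Big],\qquad c_*=\iint_{\R^2\times\R^2}\log\frac1{|x-y|}\,g_1g_1 .
\end{equation}
We suppress the dependence on $\si$. Dyson's equations are $(\dot r,\dot z)=\frac1{2r}(\p_zH,-\p_rH)$. For $r\sim1$ and $z\lec1$, the properties of $F$ give
\begin{equation}\label{Hprop}
\begin{gathered}
H=\frac r{2\pi}\log\frac z\si+O(1),\qquad \p_rH=\frac Hr+O(1),\\
\frac1z\lec\p_zH\le\frac r{2\pi z},\qquad |\p_z^2H|\le\frac{1+Cz}z\,\p_zH .
\end{gathered}
\end{equation}

To a weight $\phi$ we associate the vector field $V_\phi=\frac1r(\p_z\phi,-\p_r\phi)$, whose planar divergence is $-(V_\phi)_r/r$. For $X=(\sr,h)$, set
\[
b=h/\sqrt{L_*},\qquad \chi_X(x)=\chi(|x-X|/b),\qquad \phi_X=\tfrac12(r^2-\sr^2)\chi_X .
\]
Let $q_X$ be $\chi_X$ times the homogeneous harmonic quadratic polynomial in $x-X$ for which $\nabla V_{q_X}(X)$ is the symmetric traceless part of $\nabla V_\Phi(X)$. The coefficients of this polynomial are smooth in $X$, up to $h=0$. The purpose of $q_X$ is to make the equations of motion insensitive to the shape of the core.

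We define the \emph{position} $X(t)$ and the \emph{core size} $\si(t)$ by
\begin{equation}\label{mod}
\int\phi_X\,\om=0,\qquad M-\int q_X\,\om=\Phi(X),\qquad \si^2=a^2+\nu\int_0^t\sr\,dt' .
\end{equation}
Set $\kappa=\theta/20$ and
\[
L=\log\frac1\si,\qquad \eta=\si^{1-\kappa},\qquad \beta=\si^{1-2\kappa}h^{-1-\kappa}e^{-Nh}.
\]
The large constant $N=N(h_0,\theta)$ is fixed in Section~\ref{proof2}. Implied constants do not depend on $N$, although the rate of convergence in $o(\cdot)$ may.

Three quantities measure the distance from an ideal ring. The first is the \emph{stray circulation}
\[
m(t)=1-\max_Y\int_{B(Y,\eta)}\om\ \ge0 .
\]
For the second, let $\rho_1=10(e^{1/\theta}+h_0)$ and $\zeta=1-\chi(\rho/\rho_1)$, and let $v=K(\cdot,X)$ be the velocity of a pair of filaments at $X$ and $X^*$. The \emph{far energy} and the \emph{deficit} are
\[
\Ef=\int\zeta\,r|u-v|^2,\qquad D=H(X)-E+\Ef .
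\]

Let $[0,t_*]\subset[0,1]$ be the maximal interval on which \eqref{mod} has a $C^1$ solution, starting near $x_0$, with
\begin{equation}\label{boot}
\tfrac12\le\sr\le e^{1/\theta},\qquad \delta^{1-\theta}\le h\le2h_0,\qquad \int_{B(X,b/2)}\om\ge\tfrac12,\qquad \max(m,D,\Ef)\le\beta .
\end{equation}
Under \eqref{boot} we have $\delta^2t/2\le\si^2\lec\delta^2$. Hence $L\ge L_*-C$ and
\begin{equation}\label{sizes}
\log\frac h\si\ge\theta L-C,\qquad \beta\lec\si^{\theta-3\kappa},\qquad h\beta\lec\si^{1-3\kappa},\qquad \frac{L^2\eta}h=o(\beta).
\end{equation}
In particular $L^2m=o(1)$ and $\eta=o(b)$.

At each time, choose a point $Y=(r_c,z_c)$ attaining the maximum in the definition of $m$. By \eqref{boot}, $|Y-X|\le b/2+\eta$, so $\chi_X=1$ on $B(Y,4\eta)$. It follows that the Jacobian in $X$ of the first two equations in \eqref{mod} has rows $-(\sr,0)+o(1)$ and $-\nabla\Phi(X)+o(1)$. It is therefore uniformly invertible, and $X$ can be continued as long as the inequalities \eqref{boot} are strict.

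At $t=0$ the implicit function theorem gives $X(0)=x_0+O(a)$, and \eqref{F} gives $E(0)=H(x_0)+O(aL)$. Thus
\begin{equation}\label{init}
m(0)+|D(0)|+\Ef(0)=o(\beta(0)),
\end{equation}
and $t_*>0$. From now on we work on $[0,t_*]$.

Split the vorticity into a core and a stray part,
\[
\om^c=\chi(|x-Y|/2\eta)\,\om,\qquad \om^s=\om-\om^c ,
\]
with velocities $u^c$, $u^s$, and write $E^c=\iint G\,\om^c\om^c$ and $E^{cs}=\iint G\,\om^c\om^s$. Then $\int\om^s\le m$. The first equation in \eqref{mod} gives
\begin{equation}\label{rc}
|r_c-\sr|\lec\eta+mb .
\end{equation}
So on the support of $\om^c$ we have $|x-X|\lec\gamma$, where
\[
\gamma:=|z_c-h|+\eta+mb\lec b .
\]

We will use the $L^1\to L^\infty$ bound for the linear equation \eqref{xieq}. It is independent of the divergence-free drift, and is proved by Nash's method in \cite{FS}. Together with the comparison principle it gives, for $\la\ge0$ and $t'<t$,
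\begin{equation}\label{sup}
\|\xi(t)\|_\infty\le\la+C\big(\nu(t-t')\big)^{-3/2}\int(\xi(t')-\la)_+\,r .
\end{equation}
Since also $\|\xi\|_\infty\le a^{-2}$, we have $\|\xi\|_\infty\lec\si^{-3}$. Splitting the integral at $|x-y|=\si^2$ shows that
\begin{equation}\label{log}
0\le f\lec\si^{-3}\quad\Longrightarrow\quad\int\log_+\frac1{|x-y|}\,f(y)\,dy\le2L\int f+C\si .
\end{equation}
In particular $E^c\lec L$ and $E^{cs}\lec Lm$.

For $\rho\ge\rho_1/2$, the field $v$ is curl-free, and
\begin{equation}\label{v}
|v|+|\nabla v|+|\nabla_Xv|\lec\rho^{-3},\qquad |u^c-v|\lec(m+\gamma)\rho^{-3}.
\end{equation}
By \eqref{K} and \eqref{log},
\begin{equation}\label{us}
\int\frac{r|u^s|}{(1+\rho)^3}\lec m,\qquad \int_{\rho\le2\rho_1}r|u^s|^2\lec m(Lm+\si)\lec m .
\end{equation}
Expanding $u-v=u^s+(u^c-v)$ in $\Ef$, we conclude that
\begin{equation}\label{near}
H(X)-D=E-\Ef\le E^c+2E^{cs}+Cm .
\end{equation}

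\subsection{Motion of the core}\label{motion}

\begin{lemma}\label{ode}
On $[0,t_*]$,
\begin{align}
\dot\sr&=\frac{\p_zH(\sr,z_c)}{2\sr}+O\Big(m\big(|\dot h|+L+b^{-1}\big)+\frac\eta{h^2}\Big),\label{rdot}\\
\dot h&\le-\frac{\p_rH(X)}{2\sr}+C\Big(\beta+\frac\gamma h+(m+\gamma)\big(|\dot h|+L\big)\Big).\label{hdot}
\end{align}
\end{lemma}

\begin{proof}
Let $V=V_\phi$ and $\cD_V=V(x)\cdot\nabla_x+V(y)\cdot\nabla_y$. Since $u\cdot\nabla\phi=-V\cdot\nabla\psi$, symmetrization gives
\begin{equation}\label{sym}
\int\om\,u\cdot\nabla\phi=-\frac12\iint\cD_VG\;\om\om .
\end{equation}
With $\alpha=V_r(x)/r+V_r(y)/\rb$, we have
\begin{equation}\label{DG}
\cD_VG_0=\frac\alpha2G_0+\frac{\sqrt{r\rb}}{2\pi}SF'(S)\Big(\frac{2(x-y)\cdot(V(x)-V(y))}{|x-y|^2}-\alpha\Big).
\end{equation}
The same formula holds for the image term, with $y^*$ and $V(y)^*$ in place of $y$ and $V(y)$.

\emph{The radius.} For $\phi=\phi_X$, the field $V$ is bounded, is supported in $B(X,2b)$, and has Lipschitz constant $O(1/b)$. By \eqref{F}, $|\cD_VG|\lec b^{-1}+\log_+|x-y|^{-1}$. So by \eqref{log}, the terms of \eqref{sym} involving $\om^s$ are $O(m(b^{-1}+L))$.

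On the core $V=(0,-1)$, so only the image term survives, and there
\[
-\cD_VG=\p_zH(Y)+O(\eta/h^2).
\]
Also $\cL\phi_X=0$ on $B(X,b)$, so the viscous term in \eqref{weak} is $O(m/b)$. Differentiating the first equation in \eqref{mod}, we obtain
\[
\sr\dot\sr+O(m|\dot X|)=\tfrac12\p_zH(Y)+O\big(m(b^{-1}+L)+\eta/h^2\big).
\]
With \eqref{rc} this yields \eqref{rdot}, and also
\begin{equation}\label{Xdot}
|\dot X|\lec|\dot h|+1/h .
\end{equation}

\emph{The height.} Now take $\phi=\Phi-q_X$. The field $V_{q_X}$ has Lipschitz constant $O(1)$, so its terms involving $\om^s$ are $O(Lm)$.

For $V_\Phi=(\rho/r,-\arsinh(z/r))$, the $\om^s\om^s$ term in \eqref{sym} is non-positive, by \eqref{form} and \eqref{QPhi} applied to $\om^s$. For the mixed terms, let $x$ lie in the core. We claim that $|\cD_{V_\Phi}G|\lec1+\log_+|x-y|^{-1}$. For $|x-y|\le1/4$, the bound on \eqref{DG} follows from the smoothness of $V_\Phi$ in $r>0$. For $|x-y|>1/4$ it follows from
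\[
\sqrt{r\rb}\,\big(F(S)+S|F'(S)|\big)\lec\rb^2(1+|y|)^{-3},\qquad |V_\Phi(y)|\lec|y|/\rb .
\]
The image term is treated in the same way. So the mixed terms are $O(Lm)$.

Let both $x$ and $y$ lie in the core. By the choice of $q_X$, the symmetric part of $\nabla V(X)$ is $-V_r(X)/(2\sr)$ times the identity. Hence the large bracket in \eqref{DG} equals $-3V_r(X)/\sr+O(\gamma)$, whatever the direction of $x-y$. Also $SF'(S)=-\frac12+O(\eta)$. In the image term, the bracket equals $2V_z(X)/h-2V_r(X)/\sr+O(\gamma/h)$. Comparing with the derivatives of \eqref{H}, we find
\[
\cD_VG=\Big(\frac{V_r(X)}\sr+O(\gamma)\Big)G+\Big(V\cdot\nabla H-\frac{V_r}rH\Big)(X)+O\Big(\frac\gamma h\Big).
\]
The middle term is $O(1)$. We have $V(X)=V_\Phi(X)$, so $V_r(X)>0$, and $E^c\ge H(X)-\beta-CLm$ by \eqref{near}. Therefore
\[
\int\om\,u\cdot\nabla(\Phi-q_X)\le-\tfrac12(V_\Phi\cdot\nabla H)(X)+C\big(\beta+L(m+\gamma)+\gamma/h\big).
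\]
The viscous terms in \eqref{weak} are at most $C\nu(m+\gamma)$, because $\cL\Phi=0$ and the polynomial in $q_X$ is harmonic. Finally $\int|\nabla_Xq_X|\,\om\lec\gamma$. Differentiating the second equation in \eqref{mod} and using \eqref{Xdot}, we get, at the point $X$,
\[
\p_r\Phi\Big(\dot\sr-\frac{\p_zH}{2\sr}\Big)+\p_z\Phi\Big(\dot h+\frac{\p_rH}{2\sr}\Big)\le C\Big(\beta+\frac\gamma h+(m+\gamma)\big(|\dot h|+L\big)\Big).
\]
Here $\p_z\Phi\sim1$ and $0\le\p_r\Phi\le h$. By \eqref{rdot} and \eqref{Hprop}, the first term on the left is bounded in absolute value by a multiple of the right side. This proves \eqref{hdot}.
\end{proof}

Since $m+\gamma/h=o(1)$, it follows from \eqref{hdot}, \eqref{Hprop} and \eqref{sizes} that $\dot h<0$ and
\begin{equation}\label{down}
|\dot h|\ge(1-o(1))\frac{\p_rH(X)}{2\sr}\ge(1-o(1))\frac{\theta L}{4\pi\sr} .
\end{equation}
In particular $t_*\lec1/L_*$. Next, \eqref{rdot} gives
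\[
-o(1)|\dot h|\le\frac{\dot\sr}\sr\le\frac{1+o(1)}{\theta L_*}\,\frac{|\dot h|}h+o(1)|\dot h| ,
\]
and so
\begin{equation}\label{rbound}
-o(1)\le\log\sr\le\frac{\log(h_0/h)}{\theta L_*}+o(1)\le\frac1\theta-1+o(1).
\end{equation}
Also $\beta$ is increasing:
\begin{equation}\label{betadot}
\frac{\dot\beta}\beta=(1-2\kappa)\frac{\dot\si}\si+(1+\kappa+Nh)\frac{|\dot h|}h .
\end{equation}
Hence, for any non-decreasing function $f\ge0$ of time,
\begin{equation}\label{int}
\int_0^tf\beta\;d\log\si\le2f(t)\beta(t).
\end{equation}

\subsection{Comparison with a Gaussian}\label{gauss}

We show that the core spreads at least as fast as $g_\si$. For $\la\ge0$ let
\[
I(\la,t)=\int(\xi-\la)_+\,r,\qquad \bar I(\la,t)=\int_{\R^2}(g_\si-\la)_+,\qquad \mu(t)=\sup_{\la\ge0}\,(I-\bar I)\ \ge0 .
\]

\begin{lemma}\label{mu}
On $[0,t_*]$ we have $\mu(t)\lec\eta(t)+\int_0^tm\;d\log\si$.
\end{lemma}

\begin{proof}
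From $(g-\la r)_+\le(g-\la)_++2|r-1|g$, valid for $g\ge0$, we get $\mu(0)\lec a$. The function $\mu$ is Lipschitz, and $\dot\si/\si\sim\nu/\si^2$. So it suffices to prove $\dot\mu\le C\nu(m+\eta)/\si^2$ at times when $\mu>0$ and $\dot\mu$ exists. Fix such a time, and put
\[
A(s)=\int_{\xi>s}r,\qquad \bar A(s)=|\{g_\si>s\}|=4\pi\si^2\log_+\frac1{4\pi\si^2s},\qquad J(s)=-\frac1\nu\int_{\xi>s}\p_t\xi\;r .
\]
The functions $A$ and $J$ are right-continuous.

Since $I(0)\le1=\bar I(0)$, the supremum defining $\mu$ is attained at some $\la>0$. As $I$ is convex and $\bar I$ is $C^1$, the function $I$ is differentiable at $\la$. Thus $\{\xi=\la\}$ is a null set, and $A(\la)=\bar A(\la)$. This value is positive because $I(\la)>0$. Maximality also provides $\la_n\downarrow\la$ with $A(\la_n)\ge\bar A(\la_n)$. Moreover
\begin{equation}\label{mudot}
\dot\mu=\p_t(I-\bar I)(\la)=-\nu J(\la)+\nu\sr\,\frac{\la\bar A(\la)}{\si^2}.
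\end{equation}

Let $s>0$ be a regular value of $\xi$, and let $P(s)=\int_{\xi=s}r\,dl$, with $dl$ arclength. We apply the sharp Sobolev inequality $\sqrt{4\pi}\,\|f\|_{L^2(\R^2)}\le\int|\nabla f|$ to $f=\min(4r^2,r)\mathbf 1_{\xi>s}$. Its right side is at most $P+8A$. We have $A\le1/s$, and the part of $A$ coming from outside $B(Y,\eta)$ is at most $m/s$. So $\|f\|_2^2\ge\sr A-C(m+\eta)/s$, by \eqref{rc}. Hence
\begin{equation}\label{iso}
P(s)^2\ge4\pi\sr A(s)-C(m+\eta)/s-CA(s)^{3/2}.
\end{equation}

Next integrate \eqref{xieq} over $\{\xi>s\}$. The drift contributes zero, and the term $\frac2r\p_r\xi$ has a favourable sign, so $J(s)\ge\int_{\xi=s}|\nabla\xi|\,r\,dl$. By the coarea formula and the Cauchy--Schwarz inequality,
\[
\Big(\int_\la^{\la_n}P\,ds\Big)^2\le\big(A(\la)-A(\la_n)\big)\int_\la^{\la_n}J\,ds\le\big(\bar A(\la)-\bar A(\la_n)\big)\int_\la^{\la_n}J\,ds .
\]
Divide by $(\la_n-\la)^2$ and let $n\to\infty$. Using \eqref{iso}, $\bar A'(\la)=-4\pi\si^2/\la$ and $\la\bar A(\la)^{3/2}\lec\si$, we obtain
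\[
J(\la)\ge\frac{\sr\la\bar A(\la)-C(m+\eta)}{\si^2}.
\]
Inserting this in \eqref{mudot} finishes the proof.
\end{proof}

By \eqref{boot} and \eqref{int}, we have in particular $\mu\lec\beta$, and so $L\mu=o(1)$.

\subsection{An upper bound for the energy of the core}\label{conc}

\begin{lemma}\label{core}
There is $c>0$ such that, on $[0,t_*]$,
\[
E^c+2E^{cs}\le H(Y)-cLm+C\mu\log L+o(\beta).
\]
\end{lemma}

\begin{proof}
Let $\Theta=\log(8r_c)-2-F(4z_c^2/r_c^2)=\log z_c+O(1)$. For $x,y$ in the support of $\om^c$, \eqref{F} gives
\[
G=(1+O(\eta))\,\frac{r_c}{2\pi}\Big(\log\frac1{|x-y|}+\Theta\Big)+O\Big(\frac\eta h\Big).
\]
With $k(x)=\log_+(L\si/|x|)$, we have
\[
\log\frac1{|x-y|}\le k(x-y)+\log\frac1\eta+\mathbf 1_{|x-y|<\eta}\,\log\frac\eta{L\si}.
\]

Consider next $E^{cs}$. Pairs with $|x-y|\ge\eta$ satisfy $G\le\frac{r_c}{2\pi}(\log\frac1\eta+\Theta)+C$. This follows from \eqref{Gbound} if $|x-y|\le1$, and from \eqref{F} otherwise. Pairs with $|x-y|<\eta$ have both points outside $B(Y,\eta)$, so by \eqref{log} they contribute $O(m(Lm+\si))=O(m)$.

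The measure $\om\otimes\om$ has mass at most $1$. By the definition of $m$, it gives mass at most $1-m$ to the set $|x-y|<\eta$. Since $\log\frac1\eta+\Theta>0$, adding up the contributions gives
\begin{equation}\label{pairs}
E^c+2E^{cs}\le\frac{r_c}{2\pi}\Big[\int\om^c\,(k*\om^c)+\log\frac1{L\si}+\Theta-m\log\frac\eta{L\si}\Big]+Cm+\frac{CL\eta}h .
\end{equation}
Here $\log(\eta/L\si)\ge\kappa L/2$, which absorbs the term $Cm$.

It remains to bound the first term. Let $f$ be the symmetric decreasing rearrangement of $\om^c$ in $\R^2$, and let $\bar g=g_{\si/\sqrt{r_c+4\eta}}$. For a set $U\subset B(Y,4\eta)$ and any $\la\ge0$,
\[
\int_U\om\le\la(r_c+4\eta)|U|+\bar I(\la)+\mu .
\]
Minimizing in $\la$ shows that $\int_Bf\le\int_B\bar g+\mu$ for every disc $B$ centred at the origin. Hence $\int\varphi f\le\int\varphi\bar g+\mu\varphi(0)$ for every radially decreasing $\varphi\ge0$. We use Riesz's rearrangement inequality \cite{LL}, and then this fact with $\varphi=k*f$ and with $\varphi=k*\bar g$:
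\[
\int\om^c\,(k*\om^c)\le\int_{\R^2}f\,(k*f)\le\int_{\R^2}\bar g\,(k*\bar g)+\mu\big[(k*f)(0)+(k*\bar g)(0)\big].
\]
Since $\bar I(\si^{-2})=0$, the function $f$ is the sum of a part bounded by $C\si^{-2}$ and a part of mass at most $\mu$. By \eqref{log} and $L\mu=o(1)$, the last bracket is therefore $O(\log L)$. Finally, the Gaussian decay of $\bar g$ gives
\[
\int_{\R^2}\bar g\,(k*\bar g)=\log(L\si)+\log\frac{\sqrt{r_c}}\si+c_*+O(\eta).
\]
Substitute in \eqref{pairs}, and recall \eqref{H} and \eqref{sizes}.
\end{proof}

\begin{proposition}\label{tight}
On $[0,t_*]$,
\begin{equation}\label{good}
m+\mu\lec\frac\beta L,\qquad |H(X)-H(\sr,z_c)|\le(1+o(1))\beta,\qquad \gamma\lec h\beta .
\end{equation}
Both $E$ and $E^c$ equal $H(X)+o(1)$, and
\begin{equation}\label{kelvin}
h(t)=h_0(1-t/T)+o(1).
\end{equation}
\end{proposition}

\begin{proof}
Let $Z=H(X)-H(\sr,z_c)$. By \eqref{rc}, $|H(Y)-H(\sr,z_c)|=o(\beta)+o(Lm)$. So \eqref{near} and Lemma~\ref{core} give, with a smaller $c$,
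\begin{equation}\label{coerce}
Z+cLm\le D+C\mu\log L+o(\beta).
\end{equation}
Since $\Phi\om\ge0$, the second equation in \eqref{mod} gives
\[
\Phi(X)\ge(1-m)\Phi(Y)-C(\eta+b\gamma).
\]
As $\Phi\lec h$ and $\p_z\Phi\sim1$ near $X$, this implies $(z_c-h)_+\lec mh+\eta$. Hence
\begin{equation}\label{Zlow}
Z\ge-Cm-o(\beta).
\end{equation}
Combining \eqref{coerce}, \eqref{Zlow} and $D\le\beta$, we get $Lm\lec\beta+\mu\log L$.

Since $\mu\lec\beta$, this gives $m\lec\beta(\log L)/L$. By Lemma~\ref{mu} and \eqref{int}, the same bound holds for $\mu$. Then $\mu\log L=o(\beta)$, and repeating the argument gives $m+\mu\lec\beta/L$. The bound on $Z$ follows from \eqref{coerce} and \eqref{Zlow}, and the bound on $\gamma$ follows from $\p_zH\gec1/h$. These inequalities also show that $|D|\lec\beta$, so $E=H(X)+o(1)$. The same holds for $E^c$, by \eqref{near} and Lemma~\ref{core}.

For \eqref{kelvin}, fix $\e>0$ and consider the times at which $h\ge\e$. There $\sr=1+o(1)$ by \eqref{rbound}. Take $\phi\in C_c^\infty(\Pi_+)$ equal to $z$ near the segment $\{1\}\times[\e,h_0]$. Then $\int\phi\,\om=h+o(1)$. By \eqref{weak}, \eqref{sym} and \eqref{DG},
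\[
\frac d{dt}\int\phi\,\om=-\frac{1+o(1)}2E^c+O_\e(1)=-(1+o(1))\frac L{4\pi}.
\]
Since $L_*-C\le L\le L_*+\frac12\log\frac2t$ and $t\lec1/L_*$, we have $\int_0^tL\,dt'=L_*t+o(1)$. This proves \eqref{kelvin} while $h\ge\e$. By \eqref{down}, the remaining time is $O(\e T)$. As $\e$ is arbitrary, \eqref{kelvin} holds throughout.
\end{proof}

\subsection{The energy lost before the collision}\label{loss}

The core loses energy through viscosity, and possibly through stray vorticity which carries it far away. We first show that the viscous loss is essentially at most that of the ideal ring.

\begin{lemma}\label{visc}
On $[0,t_*]$,
\[
2\nu\int_0^t\!\!\int(1-\zeta)\,r\om^2\le\int_0^t\frac{\nu\sr^2}{4\pi\si^2}\,dt'+C\frac{\beta(t)}{L(t)} .
\]
\end{lemma}

\begin{proof}
Let $\Lambda=\si^{-2}$ and $\xi_e=(\xi-2\Lambda)_+$, so that
\[
\xi^2-\xi_e^2=2\int_0^{2\Lambda}(\xi-\la)_+\,d\la\le4\Lambda\xi .
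\]
By the definition of $\mu$, we have $\int(\xi^2-\xi_e^2)\,r\le\|g_\si\|_2^2+4\Lambda\mu$, where $\|g_\si\|_2^2=1/(8\pi\si^2)$. The weight $(1-\zeta)r^2$ is bounded, and is at most $\sr^2+C(m+\eta)$ on $B(Y,\eta)$. Hence, by \eqref{good},
\begin{equation}\label{ens}
\int(1-\zeta)\,r\om^2\le\frac{\sr^2}{8\pi\si^2}+\frac{C\beta}{L\si^2}+C\int r^2\xi_e^2 .
\end{equation}
Let $\mathcal I=\int_{\xi>\Lambda}r|\nabla\xi|^2/\xi$. We use Sobolev's inequality, the bound $\int\xi_e\le\int r|\p_r\xi_e|$, and the Cauchy--Schwarz inequality:
\[
\int r^2\xi_e^2\lec\Big(\int r|\nabla\xi_e|\Big)^2\le\mathcal I\int\om\le\mathcal I .
\]
The entropy $\mathcal B=\int_{\xi>\Lambda}(\xi\log\frac\xi\Lambda-\xi+\Lambda)\,r$ is non-negative and vanishes at $t=0$. By \eqref{xieq},
\[
\dot{\mathcal B}+\nu\mathcal I\le-\frac{\dot\Lambda}\Lambda\,I(\Lambda)\le2\mu\frac{\dot\si}\si .
\]
Multiply \eqref{ens} by $2\nu$ and integrate in time. Both error terms contribute at most $C\int_0^t(\beta/L)\,d\log\si$, and \eqref{int} applies.
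\end{proof}

\begin{lemma}\label{flux}
On $[0,t_*]$,
\[
\frac{d}{dt}\Ef+2\nu\int\zeta\,r\om^2\le(Ch+o(1))\,\beta\,\frac{|\dot h|}h .
\]
\end{lemma}

\begin{proof}
We first improve the bound on $\xi$ to
\begin{equation}\label{sup2}
\|\xi\|_\infty\lec\si^{-2-2\kappa}.
\end{equation}
If $\nu t\le a^2$, this follows from $\|\xi\|_\infty\le a^{-2}$. If $a^2/\nu<t\le T/2$, then $h\gec1$ by \eqref{kelvin}, so $\mu\lec\si^{1-2\kappa}$, and we apply \eqref{sup} with $t'=t/2$ and $\la=\si(t')^{-2}$. For $T/2\le t\le t_*$ we have $\si(t)\sim\si(T/2)$, and $\|\xi\|_\infty$ does not increase. This proves \eqref{sup2}.

In the rest of the proof, integrals and norms are three-dimensional. Let $w=u-v$ and $\Omega=\{\rho_1/2\le\rho\le3\rho_1\}$. Since $v$ is divergence-free and curl-free on the support of $\zeta$, \eqref{NS} gives
\begin{multline*}
\frac d{dt}\int\zeta|w|^2+2\nu\int\zeta|\curl u|^2=\int|w|^2(u\cdot\nabla\zeta+\nu\Delta\zeta)-2\nu\int\nabla^2\zeta:w\otimes w\\
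+2\int p\,w\cdot\nabla\zeta-2\int\zeta\,w\cdot(\p_tv+u\cdot\nabla v).
\end{multline*}
By \eqref{v} and \eqref{us}, the last term is $O\big((1+|\dot X|)(m+\gamma)+\Ef\big)$. On $\Omega$, the field $u^c$ is bounded together with its derivatives, $|w|\le|u^s|+C(m+\gamma)$, and $\|u^s\|_{L^1(\Omega)}\lec m$.

In $p=(-\Delta)^{-1}\p_i\p_j(u_iu_j)$, split $u\otimes u$ by a smooth cutoff supported in $\Omega$ and equal to $1$ near the support of $\nabla\zeta$. By the Calder\'on--Zygmund inequality, on the support of $\nabla\zeta$ we have $p=p_1+p_2+p_3$, where
\[
\|p_1\|_{3/2}\lec\|u^s\|_{L^3(\Omega)}^2,\qquad \|p_2\|_2\lec\|u^s\|_{L^2(\Omega)},\qquad \|p_3\|_\infty\lec1+E\lec L .
\]
Using $|u^s|^2\le|u^s|+|u^s|^3$, we see that the right side of the energy identity is at most
\[
C\Big((L+|\dot X|)(m+\gamma)+\Ef+\|u^s\|_{L^3(\Omega)}^3\Big).
\]
By \eqref{K} and the planar Hardy--Littlewood--Sobolev inequality $L^{6/5}\to L^3$, followed by \eqref{sup2} and \eqref{sizes},
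\[
\|u^s\|_{L^3(\Omega)}^3\lec m^{5/2}\|\xi\|_\infty^{1/2}+m^3\lec\beta^{5/2}\si^{-1-\kappa}\lec\frac\beta h\,\si^{(\theta-11\kappa)/2}\le\frac\beta h .
\]
The lemma now follows from \eqref{good}, \eqref{Xdot}, $\Ef\le\beta$ and $|\dot h|\gec L$.
\end{proof}

\subsection{Control of the deficit and the proof of Theorem~\ref{main}}\label{proof2}

We have
\[
\nabla H(X)\cdot\dot X=\p_rH\Big(\dot\sr-\frac{\p_zH}{2\sr}\Big)+\p_zH\Big(\dot h+\frac{\p_rH}{2\sr}\Big),
\]
with all derivatives taken at $X$. By \eqref{hdot}, \eqref{good} and $|\dot h|\gec L$, the second term is at most $(Ch+o(1))\beta|\dot h|/h$. So is the contribution to the first term of the error in \eqref{rdot}.

What remains comes from the difference between $z_c$ and $h$, and here the constant matters. By \eqref{down}, the last bound in \eqref{Hprop}, and \eqref{good},
\[
\frac{\p_rH(X)}{2\sr}\,\big|\p_zH(\sr,z_c)-\p_zH(X)\big|\le(1+Ch+o(1))\,\beta\,\frac{|\dot h|}h .
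\]

The dependence of $H$ on $\si$ contributes $-\nu\sr^2/(4\pi\si^2)$ to $\frac d{dt}H(X)$. Using \eqref{energy} and Lemma~\ref{flux}, we arrive at
\[
\dot D\le(1+C_0h+o(1))\,\beta\,\frac{|\dot h|}h+2\nu\int(1-\zeta)\,r\om^2-\frac{\nu\sr^2}{4\pi\si^2}.
\]
We may take $C_0$ at least as large as the constant in Lemma~\ref{flux}. It does not depend on $N$, and we now fix $N=4C_0$. By \eqref{betadot}, the first term on the right is at most $(\frac1{1+\kappa}+o(1))\dot\beta$, and the right side of Lemma~\ref{flux} is at most $(\frac14+o(1))\dot\beta$. Integrating, with \eqref{init} and Lemma~\ref{visc}, gives
\begin{equation}\label{closed}
D\le\Big(\frac1{1+\kappa}+o(1)\Big)\beta,\qquad \Ef+2\nu\int_0^t\!\!\int\zeta\,r\om^2\le\Big(\frac14+o(1)\Big)\beta .
\end{equation}

By \eqref{down}, \eqref{rbound}, \eqref{good} and \eqref{closed}, for small $\delta$ we have $t_*<1$, and all the inequalities in \eqref{boot} are strict at $t_*$, except possibly the lower bound on $h$. By maximality,
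\[
h(t_*)=\delta^{1-\theta}.
\]
Then \eqref{kelvin} gives $t_*=(1+o(1))T$, and statement 1 of the theorem follows from Proposition~\ref{tight}.

On $[T/2,t_*]$ we have $L=(1+o(1))L_*$, and $\log\si$ changes by $O(1)$. The proof of Lemma~\ref{visc} applies equally to the interval $[T/2,t_*]$. With \eqref{closed}, it shows that the energy dissipated there is at most $\frac1{2\pi}\int\sr\,d\log\si+o(1)=O(1)$. Also
\[
E=H(X)+o(1)=\frac\sr{2\pi}\log\frac h\si+O(1),
\]
and at $t=T/2$ this equals $(1+o(1))L_*/2\pi$. This proves statement 2.

Finally, by \eqref{mod},
\[
M(t_*)\le\Phi(X(t_*))+Cb^2\lec\delta^{1-\theta}.
\]
Theorem~\ref{decay}, applied with initial time $t_*$, gives statement 3. \qed

\begin{proof}[Proof of Corollary~\ref{fil}]
We may assume $\e<1$. Take $\theta=\e$, fix a small $\nu$, and let $a\to0$, so that $\delta=\sqrt\nu$. We have $E\lec L$ on $[0,t_*]$, and $E$ is decreasing. So $E(t)\lec\log\frac2{\nu t}$ for $0<t\le1$, uniformly in $a$.

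By \eqref{energy} and the Aubin--Lions lemma, a subsequence converges in $L^2_{\rm loc}(\R^3\times(0,\infty))$, and weakly in $L^2(\R^3)$ at each positive time. The bound on $E$ is integrable at $t=0$, and the initial velocities converge in $L^1_{\rm loc}$ to that of the two filaments. So every limit is a distributional solution of \eqref{NS} on $[0,\infty)$ with this initial velocity.

For $t\ge(1+\e)T$ we have $t-t_*\gec\e t$. Statement 3 of Theorem~\ref{main} and weak lower semicontinuity give
\[
\|u(t)\|_{L^2(\R^3)}^2\le C(h_0,\e)\,\nu^{\frac14-\frac34\e}\,t^{-1},
\]
which is at most $\nu^{\frac14-\e}/t$ for small $\nu$.
\end{proof}

\end{document}
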